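\documentclass[letterpaper,12pt]{article}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[margin=1in]{geometry}

\def\ZZ{\mathbb{Z}}
\def\QQ{\mathbb{Q}}
\def\RR{\mathbb{R}}
\def\CC{\mathbb{C}}
\def\U{\mathcal{U}}
\def\V{\mathcal{V}}
\def\K{\mathcal{K}}
\def\HH{\mathcal{H}}
\def\HIVE{\mathtt{HIVE}}
\def\Cone{\mathrm{Cone}}
\def\Imag{\mathrm{Im}\,}

\newtheorem{Theorem}{Theorem}
\newtheorem{prop}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{cor}[Theorem]{Corollary}
\newtheorem{question}[Theorem]{Question}
\newtheorem*{MT}{Main Theorem}
\newtheorem*{VT}{Viro's Patchworking Theorem}

\begin{document}

\title{A Converse to Viro's Theorem, and Horn's Problem\\ for Arbitrary Real Curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Viro's patchworking builds a real algebraic curve from a convex triangulation of a lattice polygon and a choice of signs. We show that, apart from compact ovals, it builds all of them. Every nonsingular real curve in a toric surface which is transverse to the boundary and has a real point on it can be deformed to a patchworked curve, with no singularities along the way except births and deaths of ovals. Moreover, the logarithms of the boundary points of the curves in one deformation class fill out, up to closure, exactly the polyhedral cones predicted by patchworking. For Vinnikov curves this is the Knutson--Tao solution of Horn's problem, and Klyachko's theorem on products of matrices follows from it. The proof uses a flow on the space of real curves which rescales the periods of $\log|x|\,d\arg y-\log|y|\,d\arg x$.
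\end{abstract}

\section{Introduction}

This paper is about two questions concerning a real plane curve and the three coordinate lines. The lines cut the curve into arcs and ovals. In what ways can the arcs be arranged? And, once the arrangement is fixed, where can their endpoints be?

The first question is a relative form of Hilbert's sixteenth problem. The main source of examples is Viro's combinatorial patchworking \cite{Viro}, which describes curves whose coefficients have very different orders of magnitude. There is no evident reason for an arbitrary curve to resemble one of these.

The second question contains Horn's problem on the eigenvalues of a sum of Hermitian matrices. Speyer \cite{Spe} showed that the multiplicative form of Horn's problem asks where a Vinnikov curve can meet the coordinate lines. He then used patchworking to show that the answer agrees, up to a bounded error, with the boundaries of the hives of Knutson and Tao. To remove the error he needed to know that the answer is a cone, and for this he appealed to a theorem of Klyachko about matrices. For other curves there are no such matrices to appeal to.

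We will show that patchworking gives the exact answer to both questions, for every Newton polygon. The terms in the following statement are defined in the next two subsections.

\begin{MT}
Let $f$ be a nonsingular real polynomial with Newton polygon $\Delta$ and at least one real boundary root. Then there are a convex triangulation $T$ of $\Delta$ and a choice of signs $\epsilon$ such that $f$ is joined to the Viro polynomials of $(T,\epsilon)$ by a solitary deformation. Given $\delta>0$, we may choose $(T,\epsilon)$ so that, in addition, $|\partial_0 h-\partial f|\le\delta$ for some $h\in\Cone(T)$.
\end{MT}

\subsection{Real Curves and their Boundaries}

Fix a two dimensional convex lattice polygon $\Delta$. Let $f=\sum f_\alpha x^\alpha$ be a real Laurent polynomial in $x=(x_1,x_2)$ with Newton polygon $\Delta$, and let $C_f\subset(\CC^*)^2$ be its zero locus. If $e$ is a lattice segment in $\Delta$ with lattice points $\alpha,\alpha+m_e,\ldots,\alpha+w_em_e$, we call $w_e$ its \emph{length} and put
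$$f_e(z)=\sum_{j=0}^{w_e} f_{\alpha+jm_e}z^j .$$
Orient the sides of $\Delta$ counterclockwise. The roots of $f_e$, for $e$ a side, are the \emph{boundary roots} of $f$. They are the points at which the closure of $C_f$ meets the boundary of the toric surface of $\Delta$. The \emph{boundary} $\partial f$ lists, for each side, the numbers $-\log|z|$ for the roots $z$ on that side, in decreasing order. Multiplying the roots around the polygon gives the \emph{Menelaus relation}
\begin{equation}\label{Men}
\sum_z\log|z|=0 .
\end{equation}

We call $f$ \emph{admissible} if its boundary roots are simple, and \emph{nonsingular} if moreover $C_f$ is smooth. A \emph{solitary node} is a real singular point with local equation $X^2+Y^2=0$. A \emph{solitary deformation} is a path of admissible real polynomials whose complex curves have no singularities other than solitary nodes. If there are no singularities at all, it is a \emph{rigid isotopy}. A \emph{class} is an equivalence class of nonsingular polynomials under solitary deformation.

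Each quadrant of $(\RR^*)^2$ is compactified by a copy of $\Delta$. In it, the real curve consists of compact \emph{ovals} and of \emph{arcs}, which join real boundary roots in pairs. The \emph{arc pattern} of $f$ records the numbers of positive and negative roots on each side, together with these pairings. In a solitary deformation, ovals may be born or die, but the arcs move by an isotopy. So the arc pattern depends only on the class.

\subsection{Patchworking}

Let $T$ be a triangulation of $\Delta$ with vertices in $\ZZ^2$. It need not use all of the lattice points. Let $\Cone(T)$ be the closed polyhedral cone of concave functions $h:\Delta\to\RR$ which are affine on each triangle. We say that $h$ is \emph{strict} if its domains of linearity are exactly the triangles, and that $T$ is \emph{convex} if a strict $h$ exists. The \emph{boundary} $\partial_0h$ lists, for each side, the successive differences of $h$ along the lattice points of that side.

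Given a sign $\epsilon_\alpha$ at each vertex $\alpha$ of $T$, the \emph{Viro polynomials} of $(T,\epsilon)$ are
$$\sum_{\alpha\text{ a vertex of }T}\epsilon_\alpha\, t^{h(\alpha)}x^\alpha ,$$
for $h$ strict and $t$ sufficiently large.

\begin{VT}
The Viro polynomials of $(T,\epsilon)$ are nonsingular and rigidly isotopic to one another. In each quadrant, give the vertex $\alpha$ the sign of $\epsilon_\alpha x^\alpha$. Then the real curve is isotopic to the union of those midlines of triangles which separate vertices of opposite signs.
\end{VT}

\begin{proof}
See \cite{Viro}, or chapter 11.5 of \cite{GKZ}.
\end{proof}

We also use the classical Newton polygon estimate for roots in one variable. If $\hat f$ is the least concave function on $\Delta$ with $\hat f(\alpha)\geq\log|f_\alpha|$, then
\begin{equation}\label{Newton}
\partial f=\partial_0\hat f+O(1),
\end{equation}
with a constant depending only on $\Delta$.

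\subsection{Results}

The Main Theorem immediately answers our first question.

\begin{cor}\label{Arcs}
A nonempty arc pattern is realized by a nonsingular real curve with Newton polygon $\Delta$ if and only if it is realized by a patchwork on a convex triangulation of $\Delta$.
\end{cor}

Convexity of a triangulation is a linear programming problem. So a realizable arc pattern of degree $n$ has a certificate which can be checked in time polynomial in $n$.

Sometimes nothing happens to the ovals either. A nonsingular real curve is \emph{dividing} if its real points disconnect its complex points.

\begin{cor}\label{Dividing}
A nonsingular dividing curve, all of whose real components meet the toric boundary, is rigidly isotopic to a patchworked curve.
\end{cor}

\begin{proof}
Suppose that the deformation of the Main Theorem contains a singular curve, and consider the first one. Just before it, the curve is dividing and has no ovals in the torus. So near the solitary node it is an annulus $X^2+Y^2=-c$ with $c>0$. This annulus is connected, invariant under conjugation and has no real points. That is impossible, since conjugation exchanges the two halves of a dividing curve.
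\end{proof}

The next theorem answers the second question. It is proved in section~\ref{BoundaryProof}.

\begin{Theorem}\label{Boundary}
Let $\K$ be a class whose members have a real boundary root. Then
$$\overline{\partial(\K)}=\bigcup_{(T,\epsilon)}\partial_0\bigl(\Cone(T)\bigr),$$
where the union is over the signed convex triangulations whose Viro polynomials lie in $\K$. Hence the same formula holds for the set of all nonsingular curves with a given nonempty arc pattern.
\end{Theorem}

There is no error term here, and no passage to a tropical limit. In particular the left hand side is a finite union of rational polyhedral cones.

Let us see what this says about Horn's problem. Take $\Delta$ to be the triangle of plane curves of degree $n$. The cone $\HIVE$ is $\Cone(T)$ for the standard triangulation into $n^2$ triangles. Let $\HH$ be the set of \emph{Vinnikov polynomials} $\det(xX+yY+zZ)$, with $X$, $Y$ and $Z$ positive definite. We quote three facts from \cite{Spe}.
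\begin{enumerate}
\item $\frac12\partial(\HH)$ is the set of triples of logarithms of singular values of matrices with $ABC=1$.
\item The polynomials in $\HH$ have positive coefficients, and the set of their coefficientwise logarithms lies between two translates of $\HIVE$.
\item (Vinnikov \cite{Vin}) A smooth curve has an equation in $\HH$ if and only if it has $\lfloor n/2\rfloor$ nested ovals in $\RR\mathbb P^2$ surrounding the triangle $x,y,z\ge0$.
\end{enumerate}
The following is the combination of the theorems of Knutson and Tao \cite{KT} and of Klyachko \cite{Kly}. The result is theirs. We include it to show that it is one case of Theorem~\ref{Boundary}.

\begin{cor}
The spectra of triples of Hermitian matrices with sum $0$, and the logarithms of the singular values of triples of matrices with product $1$, both form the cone $\partial_0(\HIVE)$.
\end{cor}

\begin{proof}
Every real component of a Vinnikov curve meets the coordinate lines, so these components persist in a solitary deformation. They continue to surround the triangle, as the boundary roots stay negative. By B\'ezout's theorem no solitary node can appear. So by fact 3 the nonsingular members of $\HH$ form a union of classes. By fact 2, the only $(T,\epsilon)$ in these classes is the standard triangulation with all signs positive. Nonsingularity is a nonempty Zariski open condition on $(X,Y,Z)$, so nonsingular curves are dense in $\HH$. Finally, $\partial(\HH)$ is closed, by fact 1 and the compactness of the unitary group. Theorem~\ref{Boundary} now gives the multiplicative statement.

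If $A+B+C=0$, apply that statement to $(e^{tA},e^{tB},e^{-tB}e^{-tA})$, divide by $t$ and let $t\to0^+$. This puts the spectra in $\partial_0(\HIVE)$. Conversely, let $b\in\partial_0(\HIVE)$ and solve the multiplicative problem for $tb$. By polar decomposition there are Hermitian $A_t$, $B_t$, $C_t$ with spectra $b$ such that $e^{tA_t}e^{tB_t}e^{tC_t}$ is unitary. Then $A_t+B_t+C_t=O(t)$, and we take a convergent subsequence as $t\to0^+$.
\end{proof}

\subsection{The Method, and Earlier Work}

We attach to a real curve the cohomology class of a closed $1$-form $\eta$, and deform the curve so that this class is multiplied by $s$. Complex conjugation changes the sign of $\eta$. For a generic curve, therefore, only cycles which are invariant under conjugation can shrink to a point, and these belong to solitary nodes. As $s\to\infty$ the deformation expands volume as fast as the dimension allows. This forces some of the limiting tropical curves to have the largest possible number of parameters, and those are patchworks.

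Apart from \cite{Spe}, the closest earlier work is that of Kenyon and Okounkov \cite{KO}. They use the constants in the Ronkin function, which are periods of $\eta$, as coordinates on the space of Harnack curves. Speyer suggested that Ronkin functions should be useful for Vinnikov curves as well. The relation between $\eta$ and averages of $\log|f|$ is due to Deninger \cite{Den}; see \cite{PR} for the Ronkin function. Rescaling periods is the idea behind the attractor flow on the base of an integrable system \cite{KS}. The limits in section~\ref{Limits} are Mikhalkin's complex tropical curves \cite{Mik}.

Patchworking has known limitations. On unimodular triangulations it misses some arrangements of ovals; see \cite{GJ} for recent work. In the other direction, Orevkov \cite{Ore} has found a combinatorial patchwork whose position relative to the coordinate lines is not that of any algebraic curve of the same degree. Corollary~\ref{Arcs} says nothing about ovals in the torus, so it does not settle Hilbert's problem itself.

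\section{Periods}

Write $\log x_j=u_j+i\theta_j$, with $u=(u_1,u_2)$ and $\theta=(\theta_1,\theta_2)$, and set
$$\Omega=\frac{dx_1}{x_1}\wedge\frac{dx_2}{x_2},\qquad \eta=u_1\,d\theta_2-u_2\,d\theta_1 .$$
Then $d\eta=\Imag\Omega$, so $\eta$ is closed on every complex curve. It changes sign under complex conjugation and is preserved by monomial changes of coordinates in $SL_2(\ZZ)$. On a reduced singular curve $\eta$ has a continuous primitive near each point, constructed branch by branch. So it always defines a class $[\eta]\in H^1(C_f,\RR)^-$, where the superscript denotes the part on which conjugation acts by $-1$.

Let $\Pi(f)\subset\RR$ be the group of integrals of $\eta$ over integral cycles of $C_f$. A small loop around the puncture at a boundary root $z$ shows that
\begin{equation}\label{Residue}
2\pi\log|z|\in\Pi(f).
\end{equation}

\subsection{A Space of Curves}

Fix a nonsingular polynomial with $r\ge1$ real boundary roots and $c$ conjugate pairs of boundary roots. Fix a vertex $v_0$ of $\Delta$, and rescale so that the coefficient there is $\pm1$. Let $\U$ be the set of real polynomials with Newton polygon $\Delta$ and the same coefficient at $v_0$, whose boundary roots are obtained from the given ones by changing their absolute values. We keep the arguments fixed, and we require roots on the same side with the same argument to remain distinct and in the same order.

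The logarithms of the absolute values are subject only to (\ref{Men}) and these inequalities, and they determine the coefficients on the boundary of $\Delta$. So, if $\Delta$ has $g$ interior lattice points, $\U$ is a semialgebraic manifold of dimension
$$N=g+r+c-1 .$$
Let $H(f)$ be the maximum of $2$, the numbers $|f_\alpha|$, the numbers $|f_v|^{-1}$ for $v$ a vertex of $\Delta$, and the numbers $|\mathrm{disc}\,f_e|^{-1}$ for $e$ a side. The sets $\{H\le R\}\subset\U$ are compact.

Let $\V\subset\U$ be the open semialgebraic set of those $f$ for which $C_f$ is irreducible and has at worst solitary nodes. If $f\in\U$ is nonsingular then $C_f$ is a connected surface of genus $g$ with $r+2c$ punctures, so $f\in\V$. Its real locus has $r$ arcs, and hence Euler characteristic $r$. By the Lefschetz formula, conjugation has trace $1-r$ on $H^1(C_f)$, which has rank $2g+r+2c-1$. Thus $H^1(C_f,\ZZ)^-$ has rank $N$.

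These lattices form a local system on all of $\V$. Indeed, let $f_0\in\V$ have nodes, let $f$ be a nearby real polynomial and let $\delta_i\subset C_f$ be the vanishing cycles. Collapsing them identifies $H^1(C_{f_0},\ZZ)$, equivariantly, with the classes on $C_f$ which vanish on the $\delta_i$. For either sign of $a$, conjugation acts trivially on the homology of the annulus $X^2+Y^2=a$. So every anti-invariant class vanishes on the $\delta_i$, and $H^1(C_{f_0},\ZZ)^-=H^1(C_f,\ZZ)^-$.

Writing $[\eta]$ in a local basis of this local system gives a map from an open subset of $\V$ to $\RR^N$, which we call a \emph{period chart}. Two period charts differ locally by an element of $GL_N(\ZZ)$. Since $H^1(C_f,\ZZ)^-$ is a direct summand of $H^1(C_f,\ZZ)$, the coordinates of $f$ in a period chart generate $\Pi(f)$.

\subsection{Periods are Local Coordinates}

\begin{prop}\label{Charts}
Period charts are local homeomorphisms.
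\end{prop}

\begin{proof}
Let $f_0\in\V$ have nodes $p_1,\ldots,p_k$, where $k$ may be $0$. Let $\tilde C$ be the normalization of $C_{f_0}$. Its compactification has genus $g-k$.

First consider a path in $\U$ through $f_0$ along which the nodes persist. Its tangent vector $\dot f$ vanishes at the $p_i$. Since $d\eta=\Imag\Omega$, the derivative of $[\eta]$ in $H^1(\tilde C,\RR)$ is the class of $\Imag\omega$, where $\omega=-\dot f\,\Omega/df_0$. The form $\omega$ is holomorphic on $\tilde C$. At a boundary root $z$ it has at most a simple pole, with residue $\pm\dot z/z$, and this residue is real because $\arg z$ is fixed. Suppose that $\Imag\omega$ is exact. Then the residues vanish, so $\omega$ is a holomorphic form with real periods on a compact curve, and $\omega=0$. So $\dot f$ is a constant multiple of $f_0$, and the coefficient at $v_0$ shows that $\dot f=0$. This proves the proposition when $k=0$.

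Now let $k>0$. Polynomials supported in the interior of $\Delta$ and vanishing at the $p_i$ inject, by the same formula, into a space of holomorphic forms of dimension $g-k$. So the nodes impose independent conditions on the $g$ interior coefficients. (This is Brusotti's argument.) For complex $f$ near $f_0$, put
$$Z_i(f)=\int_{\delta_i}\log x_1\;d\log x_2 .$$
By the Morse lemma, $Z_i$ is a nonvanishing holomorphic function times the critical value of $f$ near $p_i$. Its imaginary part is $\int_{\delta_i}\eta$, so $Z_i$ is real on $\U$. Hence we can complete the $Z_i$ to a real analytic coordinate system $(Z,\zeta)$ on $\U$.

Lift a cycle $\gamma$ of $C_{f_0}$ to the nearby smooth curves. By the Picard--Lefschetz formula, with the appropriate sign convention for intersection numbers,
$$\int_\gamma\eta\;-\;\sum_j\langle\gamma,\delta_j\rangle\,\Imag\frac{Z_j\log Z_j}{2\pi i}$$
is a single valued function of the complex polynomial $f$. It is pluriharmonic and bounded, so it extends pluriharmonically across the divisors $Z_j=0$. On $\U$ we therefore have
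$$[\eta]=\sum_j w_j\,\delta_j^*+A(Z,\zeta),\qquad w_j=-\frac1{2\pi}Z_j\log|Z_j| ,$$
where $A$ is real analytic and $\delta_j^*=\langle\,\cdot\,,\delta_j\rangle$.

Near $0$, the map $Z_j\mapsto w_j$ is a homeomorphism whose inverse is $C^1$ with derivative $0$ at $0$. So $[\eta]$ is a $C^1$ function of $(w,\zeta)$, and at $f_0$ its $w_j$-derivative is $\delta_j^*$. The classes $\delta_j^*$ are independent, because $\tilde C$ is connected, and they pull back to zero on $\tilde C$. We saw above that the $\zeta$-derivatives have independent pullbacks to $\tilde C$. The inverse function theorem finishes the proof.
\end{proof}

Lebesgue measure in the period charts thus defines a measure $\mu$ on $\V$, positive on nonempty open sets.

\subsection{Finitely Many Charts Suffice}

The monodromy of the local system may be infinite, and we need a way to control it. \emph{Definable} will mean definable in the o-minimal structure $\RR_{\mathrm{an},\exp}$ \cite{DMM}. We use the standard properties of such structures \cite{vdD}: in a definable family, the number of connected components is bounded; a definable family is definably trivial over each piece of a finite partition of its base; and a bounded definable function of one variable has one sided limits. We also use the theorem of Cluckers and Miller \cite{CM} that sums of products of globally subanalytic functions and their logarithms are closed under integration with parameters. In particular such integrals are definable.

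\begin{Lemma}\label{Pieces}
There are a constant $K$ and a partition of $\V$ into finitely many semialgebraic pieces $W$, each of which either has dimension less than $N$ or is open and consists of nonsingular polynomials, with the following properties.
\begin{enumerate}
\item On each piece there is a definable map $\phi_W:W\to\RR^N$ which is locally the restriction of a period chart.
\item The coordinates of $\phi_W(f)$ are fixed integer combinations of integrals of $\eta$ over finitely many loops in $C_f$. On these loops, the total variation of $\theta$ is at most $K$, while $|u|$ and the total variation of $u$ are at most $K\log H(f)$.
\end{enumerate}
In particular, $\phi_W(f)=O(\log H(f))$.
\end{Lemma}

\begin{proof}
Let $q=\sum_j(|x_j|^2+|x_j|^{-2})$. For $f\in\U$, let $Q(f)$ be the largest value of $q$ at a singular point of $C_f$ or a critical point of $q$ on $C_f$. Near each puncture, $C_f$ and all nearby curves are graphs over a fixed punctured disc with coordinate $w$, and $x_j$ is $w^{a_j}$ times a unit, with $(a_1,a_2)\neq0$. So $q$ has no critical points for small $w$, uniformly, and $Q$ is locally bounded on $\U$. Its supremum on $\{H\le R\}$ is a finite semialgebraic function of $R$. Hence $Q$ is bounded by a power of $H$.

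The compact sets $C_f\cap\{q\le Q(f)+1\}$ are deformation retracts of the $C_f$, and they form a semialgebraic family. Partition $\V$ into cells, compatibly with the locus of singular curves, over which this family is semialgebraically trivial. On each cell we get continuous semialgebraic families of loops which generate $H_1(C_f,\ZZ)$. Suitable integer combinations of them are dual to a basis of $H^1(C_f,\ZZ)^-$. These define $\phi_W$, which is definable by \cite{CM}.

On the loops, $|u|=O(\log H)$ by the bound on $Q$. In a semialgebraic family of loops, the level sets of $|x_j|$ and of $x_j/|x_j|$ have boundedly many components. This gives the bounds on total variation.
\end{proof}

The pieces of dimension less than $N$ have $\mu$-measure zero, because their images under $\phi_W$ are definable of dimension less than $N$.

\section{The Scaling Flow}

Multiplication by $s>0$ in $\RR^N$ commutes with $GL_N(\ZZ)$. So it defines a local flow $f\mapsto f^{(s)}$ on $\V$, with $f^{(1)}=f$. Each trajectory is defined on a maximal open subinterval of $(0,\infty)$. On its domain, the map $f\mapsto f^{(s)}$ is injective and multiplies $\mu$ by $s^N$. A trajectory is a solitary deformation.

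We have $\Pi(f^{(s)})=s\,\Pi(f)$, and this group is countable. This gives a convenient principle:
\begin{equation}\label{Principle}
\text{if $p(s)\in\Pi(f^{(s)})$ is continuous on an interval, then $p(s)/s$ is constant.}
\end{equation}
By (\ref{Residue}), the flow raises the absolute value of each boundary root to the power $s$. Thus
\begin{equation}\label{ScaleBoundary}
\partial f^{(s)}=s\,\partial f .
\end{equation}

\subsection{Growth of the Coefficients}

Let $N_f(u)$ be the Ronkin function, that is, the average of $\log|f|$ over the torus $\log|x_j|=u_j$. We say that $\alpha$ \emph{dominates} at $u$ if $|f_\alpha x^\alpha|>\sum_{\beta\ne\alpha}|f_\beta x^\beta|$ on this torus. Where $\alpha$ dominates, $N_f(u)-\langle\alpha,u\rangle$ is locally constant in $u$. Where $v_0$ dominates, the constant is $\log|f_{v_0}|=0$. The next lemma is a version of Deninger's formula.

\begin{Lemma}\label{Ronkin}
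If $f\in\V$ and $\alpha$ dominates at $u$, then $2\pi\bigl(N_f(u)-\langle\alpha,u\rangle\bigr)\in\Pi(f)$.
\end{Lemma}

\begin{proof}
Join $u$ by a segment to a point $u'$ at which $v_0$ dominates. Let $M\subset(\CC^*)^2$ be the three dimensional manifold lying over the segment. By Sard's theorem, after a small translation of the segment, $M$ avoids the nodes and meets $C_f$ transversally in a closed $1$-manifold $\gamma$. On $M\setminus\gamma$, consider
$$\xi=\log|f|\;d\theta_1\wedge d\theta_2+\eta\wedge d\arg f .$$
The real part of the identity $d\log f\wedge\Omega=0$ says that $d\xi=d\log|f|\wedge du_1\wedge du_2$, and this vanishes on $M$. On the torus over $u$, the form $d\arg f$ is cohomologous to $\langle\alpha,d\theta\rangle$. So the integral of $\xi$ there is $4\pi^2(N_f(u)-\langle\alpha,u\rangle)$. Similarly, the integral over the torus over $u'$ is $0$. The integral over the boundary of a thin tube around $\gamma$ tends to $\pm2\pi\int_\gamma\eta$. Now apply Stokes' theorem.
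\end{proof}

\begin{prop}\label{Growth}
Let $f$ range over a compact subset of $\V$. Wherever $f^{(s)}$ is defined, $H(f^{(s)})$ is bounded for $s$ in a compact subset of $(0,\infty)$, and $\log H(f^{(s)})=O(s)$ for $s\ge1$.
\end{prop}

\begin{proof}
We know exactly how the boundary roots move, and this gives the required bounds on the vertex coefficients and the discriminants. It remains to bound the other coefficients from above.

Choose $L$ so that $e^{-L}\,\#(\Delta\cap\ZZ^2)\le 0.1$. For $\alpha\in\Delta\cap\ZZ^2$, set
$$\rho_\alpha=N_f(2L\alpha)-L|\alpha|^2,\qquad \rho=\max_\alpha\rho_\alpha,\qquad \sigma=\max_\alpha\bigl(\log|f_\alpha|+L|\alpha|^2\bigr),$$
and $\kappa_\alpha=|f_\alpha|\,e^{L|\alpha|^2-\sigma}$, so that $\max\kappa_\alpha=1$. On the torus over $2L\alpha$ we have
$$|f_\beta x^\beta|\,e^{-L|\alpha|^2-\sigma}=\kappa_\beta\, e^{-L|\alpha-\beta|^2}.$$
Therefore $|e^{\rho_\alpha-\sigma}-\kappa_\alpha|\le0.1$, and $\alpha$ dominates at $2L\alpha$ if $\kappa_\alpha>1/2$. It follows that $|\rho-\sigma|\le1$, and that near any given $f$, only those $\alpha$ with $\kappa_\alpha>1/2$ contribute to the maximum $\rho$.

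For such an $\alpha$, Lemma~\ref{Ronkin} says that $2\pi(\rho_\alpha-L|\alpha|^2)\in\Pi(f)$. By (\ref{Principle}), along a trajectory
$$\frac{d}{ds}\,\frac{\rho_\alpha}{s}=-\frac{L|\alpha|^2}{s^2}.$$
So $\rho/s$ is locally Lipschitz, with derivative $O(s^{-2})$. Integrating,
$$\rho(f^{(s)})=s\,\rho(f)+O(|s-1|).$$
Since $\log|f_\alpha|\le\sigma\le\rho+1$, we are done.
\end{proof}

\subsection{Almost Every Trajectory is Complete}

\begin{prop}\label{Complete}
For $\mu$-almost every $f\in\V$, the polynomial $f^{(s)}$ is defined for all $s>0$.
\end{prop}

The first step is to prevent a trajectory from spiralling into the discriminant through infinitely many changes of chart.

\begin{Lemma}\label{Crossings}
Let $W$ be a piece of dimension less than $N$ and let $R>1$. For almost every $f$, there are only finitely many $s\in[1/R,R]$ with $f^{(s)}\in W$ and $H(f^{(s)})\le R$.
\end{Lemma}

\begin{proof}
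Let $D=(W\cap\{H\le R\})\times[1/R,R]$. The number $n(f)$ to be bounded is the number of preimages of $f$ under the partially defined map $(w,s)\mapsto w^{(1/s)}$ on $D$. Locally on its domain, and in a suitable period chart, this map is $\psi(w,s)=\phi_W(w)/s$. Cutting the domain into countably many Borel sets on which this description holds, we get
$$\int_\V n\,d\mu\le\int_{\RR^N}\#\psi^{-1}(a)\,da .$$
The map $\psi$ is definable and $\dim D\le N$. So, outside a set of measure zero, its fibers are finite and of bounded size. Its image is bounded by Lemma~\ref{Pieces}. Hence the integral is finite.
\end{proof}

The second step explains why solitary nodes are special.

\begin{Lemma}\label{Milnor}
Let $f_*\in\U$ be irreducible, with a singular point $p$ which is not a solitary node. Let $B$ be a conjugation invariant union of small Milnor balls around $p$ and $\bar p$. If $f\in\U$ is nonsingular and close to $f_*$, then $C_f\cap B$ contains a loop whose class in $H_1(C_f,\ZZ)$ is not invariant under conjugation.
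\end{Lemma}

\begin{proof}
Put $M=C_f\cap B$. Every component of $C_f\setminus M$ contains a puncture, so $H_1(M)$ injects into $H_1(C_f)$. The Milnor fiber at $p$ is connected, with first Betti number $b\ge1$ equal to the Milnor number. If $p\ne\bar p$, conjugation exchanges the two components of $M$, and we are done.

If $p$ is real, the Lefschetz formula says that the trace of conjugation on $H_1(M)$ is $1-a$, where $a\ge0$ is the number of real components of $M$ which are intervals. If conjugation acts trivially, then $b=1-a$, so $b=1$ and $a=0$. Then $p$ is a node with no real branches, contrary to our hypothesis.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{Complete}]
Almost every $f$ satisfies the conclusion of Lemma~\ref{Crossings} for all $W$ and all integers $R$, and has period coordinates which are linearly independent over $\QQ$. Take such an $f$. The second property is preserved by the flow, and it means that $\int_\gamma\eta=0$ only if the class of $\gamma$ is invariant under conjugation.

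Suppose that the interval of definition of the trajectory has an endpoint $s_*\in(0,\infty)$. By Proposition~\ref{Growth}, the trajectory stays in a compact subset of $\U$ as $s\to s_*$. So it eventually avoids the lower dimensional pieces, and remains in one open piece $W$. There it satisfies $\phi_W(f^{(s)})=sa$ for a fixed vector $a$. Since $\phi_W$ is a local homeomorphism, the graph of this last part of the trajectory is a connected component of the definable set $\{(s,f'):\phi_W(f')=sa\}$, taken over the same interval. So it is definable, and $f^{(s)}$ converges to some $f_*\in\U$. If $f_*$ were in $\V$, the trajectory would continue. So there are two cases.

\textbf{Case 1:} $f_*$ is reducible over $\CC$.

The Menelaus relation for a factor says that $\sum\log|z|=0$ for a nonempty proper subset of the boundary roots. Since all of the $\log|z|$ are scaled by the same factor, this relation also holds for $f$. It is an integer relation among periods, so by our choice of $f$ it holds identically near $f$. It is therefore a multiple of (\ref{Men}). A real root has coefficient $0$ or $1$ in our relation and coefficient $1$ in (\ref{Men}). So the subset is empty or everything, a contradiction.

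\textbf{Case 2:} $f_*$ is irreducible and has a singular point which is not a solitary node.

Let $B$ be as in Lemma~\ref{Milnor}. For $s$ near $s_*$, the family $C_{f^{(s)}}\cap B$ is definably trivial. So there is a continuous definable family of loops $\gamma_s$ in it whose classes are not invariant. By (\ref{Principle}), $\int_{\gamma_s}\eta=\lambda s$ with $\lambda\ne0$.

A definable family of loops in a bounded set has bounded length. Parametrize the $\gamma_s$ with constant speed. A subsequence converges uniformly to a Lipschitz loop in $C_{f_*}\cap B$, and the integrals of $\eta$ converge with it. But the components of $C_{f_*}\cap B$ are contractible, so $\eta$ has a continuous primitive there and the limit is $0$. This contradicts $\lambda s_*\ne0$.
\end{proof}

\section{Proof of the Main Theorem}

\subsection{Limits of Periods}\label{Limits}

Let $f_m\in\U$ be a sequence with $\log H(f_m)=O(s_m)$, where $s_m\to\infty$. After passing to a subsequence, each $s_m^{-1}\log|f_{m,\alpha}|$ has a limit in $[-\infty,\infty)$, which is finite at the vertices of $\Delta$. Let $h$ be the least concave majorant of these limits, so $h(v_0)=0$. Let $T$ be the subdivision of $\Delta$ into domains of linearity of $h$. Passing to a further subsequence, for each edge $e$ of $T$ the arguments of the $w_e$ roots of $f_{m,e}$ converge. We call their limits the \emph{phases} of $e$. The multiset of phases is symmetric under negation.

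We say that such a subsequence is \emph{simple} if
\begin{enumerate}
\item $T$ is a triangulation, and no triangle has a lattice point in its interior;
\item every edge has length $1$ or $2$;
\item the phases of the edges of length $2$ are not multiples of $\pi$.
\end{enumerate}

\begin{prop}\label{Simple}
There is a set $Y\subset\RR^N$ of measure zero with the following property. If the $f_m$ lie in one piece $W$, with $\log H(f_m)=O(s_m)$, and $\phi_W(f_m)/s_m$ converges to a point outside $Y$, then $(f_m)$ has a simple subsequence.
\end{prop}

\begin{proof}
Pass to a subsequence as above. Let $\Gamma\subset\RR^2$ be the tropical curve of $h$, which is the corner locus of $\max_\alpha(h(\alpha)+\langle\alpha,u\rangle)$. Its edge dual to $e$ is perpendicular to $m_e$, and is bounded exactly when $e$ is an interior edge. In that case, write its Euclidean length as $\ell_e|m_e|$. For fixed $T$, the vertices of $\Gamma$ and the $\ell_e$ are linear functions of $h$.

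\textbf{Step 1:} \emph{Limits of points.} If $x_m\in C_{f_m}$ and $u(x_m)/s_m\to P$, then $P\in\Gamma$, as no monomial can dominate at a zero. Suppose that $P$ is interior to the edge dual to $e$. Then the monomials off $e$ are negligible. So, writing $z$ for the value of the monomial $x^{m_e}$ at $x_m$, the number $f_{m,e}(z)$ is negligible compared with its largest term. If the $z_i$ are the roots of $f_{m,e}$, this gives
$$\prod_i\frac{|z-z_i|}{|z|+|z_i|}\longrightarrow0 .$$
Hence every limit of $\arg z=\langle m_e,\theta(x_m)\rangle$ is a phase of $e$.

\textbf{Step 2:} \emph{Limits of integrals.} Let $\gamma_m\subset C_{f_m}$ be one of the loops of Lemma~\ref{Pieces}. We can parametrize it by $[0,1]$, and lift $\theta$ to $\RR^2$, so that $(u/s_m,\theta)$ is uniformly bounded and uniformly Lipschitz. A subsequence converges uniformly to a Lipschitz path $(P,\Theta)$, and the derivatives converge weakly. With $a\times b=a_1b_2-a_2b_1$, we get
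$$\frac1{s_m}\int_{\gamma_m}\eta\longrightarrow\int_0^1P\times\Theta'\,dt .$$
Here $P$ is a loop in $\Gamma$ and $\Theta(1)-\Theta(0)\in2\pi\ZZ^2$.

While $P$ is interior to the edge dual to $e$, Step 1 shows that $\langle m_e,\Theta\rangle$ is constant and congruent to a phase modulo $2\pi$. So $\Theta'$ is parallel to that edge. Consequently, as long as $P$ lies in the open star of a vertex $V$ of $\Gamma$, we have $P\times\Theta'=V\times\Theta'$ almost everywhere. Cut the loop into finitely many intervals, each of which maps into one open star, and sum by parts. The integral becomes a term $V\times(\Theta(1)-\Theta(0))$ plus finitely many terms $(V-V')\times\Theta(t)$, where $P(t)$ is interior to the edge from $V$ to $V'$. Each of the latter equals $\pm\ell_e\langle m_e,\Theta(t)\rangle$.

Thus every coordinate of $\lim\phi_W(f_m)/s_m$ is an integer combination of the following numbers: $2\pi$ times the coordinates of the vertices of $\Gamma$; the $\pi\ell_e$; and the products $\ell_e\vartheta$, where $e$ is an interior edge and $\vartheta\in(0,\pi)$ is a phase of $e$.

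\textbf{Step 3:} \emph{Counting parameters.} Let $k_e$ be the number of phases of $e$ in $(0,\pi)$, with multiplicity. Let $d_T$ be the dimension of the space of continuous functions which are affine on the cells of $T$ and vanish at $v_0$. By Step 2, the limit lies in the image of one of countably many polynomial maps $\RR^d\to\RR^N$, where
$$d=d_T+\sum_{e\text{ interior}}k_e .$$
Let $Y$ be the union of all of these images, over all $T$ and $(k_e)$ with $d<N$. It has measure zero.

Suppose that $d\ge N$. Let $T$ have $v_b$ vertices on the boundary of $\Delta$ and $v_i$ in the interior. Then
$$d_T\le v_b+v_i-1,\qquad v_b\le r+c,\qquad k_e\le\lfloor w_e/2\rfloor\le w_e-1,\qquad v_i+\sum_{e\text{ interior}}(w_e-1)\le g .$$
The second inequality holds because, by (\ref{Newton}), the boundary edges of $T$ on a side correspond to the distinct limits of $s_m^{-1}\log|z|$ for the roots on that side. Together these inequalities give $d\le N$, so they are all equalities.

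Equality in the first means that every cell is a triangle. Equality in the last means that no cell has an interior lattice point. Equality in the third means that each interior edge has length $1$, or has length $2$ and a phase in $(0,\pi)$. Equality in the second means that each boundary edge accounts for exactly one real root or one conjugate pair. In the latter case the estimate of Step 1, applied to this pair, shows that the phases of the edge are its arguments, which are fixed and are not multiples of $\pi$. So the subsequence is simple.
\end{proof}

\subsection{From a Simple Sequence to a Viro Polynomial}

\begin{Lemma}\label{ToViro}
Let $(f_m)$ be simple, and suppose that the sign $\epsilon_\alpha$ of $f_{m,\alpha}$ at each vertex of $T$ is independent of $m$. For large $m$, there is a solitary deformation from $f_m$ to a Viro polynomial of $(T,\epsilon)$.
\end{Lemma}

\begin{proof}
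Every lattice point of $\Delta$ is either a vertex of $T$ or the midpoint of an edge $e=[\alpha,\beta]$ of length $2$. For such an edge, the condition on phases says that $\epsilon_\alpha=\epsilon_\beta$ and that
$$b_e=f_{m,(\alpha+\beta)/2}\big/\sqrt{f_{m,\alpha}f_{m,\beta}}$$
converges to a point of $(-2,2)$. Deform $f_m$ by moving each $b_e$ linearly to $0$ and, at each vertex, moving $\log|f_{m,\alpha}|$ linearly to $s_mh(\alpha)$. This path ends at a Viro polynomial.

Let $F_m$ be any polynomial on the $m$-th path, and suppose that $x_m$ is a singular point of its curve, for infinitely many $m$. Divide the terms $F_{m,\alpha}x_m^\alpha$ by the largest of their absolute values, and pass to limits $a_\alpha$. The polynomial $G=\sum a_\alpha x^\alpha$ is nonzero and singular at $(1,1)$. At the vertices, $\log|F_{m,\alpha}|=s_m(h(\alpha)+o(1))$, and $h$ is strict. So the vertices with $a_\alpha\ne0$ span a face of $T$. A midpoint term is at most twice the geometric mean of its two neighbors, so this face is the Newton polygon of $G$.

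The face is not a vertex or an edge, since the edge polynomials are binomials of length $1$ or quadratics with $|b_e|<2$. So it is a triangle. By Pick's formula there are three possibilities. If its sides have lengths $(1,1,1)$ or $(1,1,2)$, then in suitable monomial coordinates $G=0$ is the graph of a polynomial, and is smooth. Otherwise the lengths are $(2,2,2)$ and the triangle is twice a unimodular one.

In this last case, rescale the variables and $F_m$ by positive real numbers so that the three vertex coefficients are $\pm1$. Along a subsequence, $F_m$ converges to the equation of a real conic, and $x_m$ converges to a singular point of this conic in the torus. The boundary roots of the conic are simple and not real. So it is a pair of distinct conjugate lines, meeting in a solitary node. For large $m$, the point $x_m$ is then the unique critical point of $F_m$ near this node, so it too is a solitary node.

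Hence, for large $m$, every singular point on the path is a solitary node. The same limiting argument on a side of $\Delta$ shows that the boundary roots stay simple.
\end{proof}

\subsection{The Proof}

Let $f$ be as in the Main Theorem, and construct $\U$ and $\V$ from it. Let $O\subset\V$ be a small closed ball around $f$, consisting of nonsingular polynomials $f'$ with $|\partial f'-\partial f|\le\delta$. Let $O'\subset O$ be the set of points with complete trajectories. By Proposition~\ref{Complete}, $\mu(O')>0$.

For each positive integer $s$, the set $O'^{(s)}$ has measure $s^N\mu(O')$. There are finitely many open pieces $W$. On each of them $\phi_W$ is a definable local homeomorphism, so its fibers are finite and of bounded size. Hence there are an open piece $W$ and a constant $\lambda>0$ such that
$$A_s=\frac1s\,\phi_W\bigl(O'^{(s)}\cap W\bigr)$$
has Lebesgue measure at least $\lambda$ for infinitely many $s$. By Lemma~\ref{Pieces} and Proposition~\ref{Growth}, all of the $A_s$ lie in one bounded set. So the points which belong to infinitely many $A_s$ form a set of measure at least $\lambda$. Choose such a point $a$ outside $Y$.

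We obtain $s_m\to\infty$ and $f'_m\in O'$ such that $f_m=(f'_m)^{(s_m)}$ lies in $W$ and $\phi_W(f_m)=s_ma$. Also $\log H(f_m)=O(s_m)$. By Proposition~\ref{Simple}, we may assume that $(f_m)$ is simple, with triangulation $T$ and strict function $h\in\Cone(T)$. We may also assume that the signs $\epsilon$ at the vertices are constant. Fix a large $m$. Travel from $f$ to $f'_m$ inside $O$, then along the flow to $f_m$, and then along the path of Lemma~\ref{ToViro}. This is the required solitary deformation.

Finally, by (\ref{Newton}) and (\ref{ScaleBoundary}),
$$\partial_0h=\lim\frac{\partial f_m}{s_m}=\lim\partial f'_m ,$$
which is within $\delta$ of $\partial f$. \qed

\subsection{Proof of Theorem~\ref{Boundary}}\label{BoundaryProof}

There are finitely many $(T,\epsilon)$, and a linear image of a closed polyhedral cone is closed. So the right hand side is closed, and the Main Theorem shows that it contains $\overline{\partial(\K)}$.

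For the other inclusion we run the flow backwards. Suppose that the Viro polynomials of $(T,\epsilon)$ lie in $\K$. Let $h\in\Cone(T)$ be strict, and let $F_t$ be the corresponding Viro polynomial. By (\ref{Newton}),
$$\partial F_t=(\log t)\,\partial_0h+O(1).$$
Construct $\V$ from $F_t$. By Proposition~\ref{Complete}, we can perturb $F_t$ within $\K$, changing its boundary by at most $1$, so that its trajectory is complete. Follow this trajectory to $s=1/\log t$. By (\ref{ScaleBoundary}), the resulting polynomial has boundary $\partial_0h+O(1/\log t)$. It may have solitary nodes, but the nonsingular polynomials near it in $\V$ belong to $\K$. Letting $t\to\infty$, we find that $\partial_0h\in\overline{\partial(\K)}$. Strict functions are dense in $\Cone(T)$, so we are done. \qed

\section{Future Directions}

\subsection{Ovals}

The form $\eta$ cannot see an oval in the torus, because the oval is invariant under conjugation. This is the only reason that ovals are missing from our results. The natural measure of the size of an oval is its area with respect to $du_1\wedge du_2$, and we have no control over this area along the flow.

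\begin{question}
Is there a condition on a curve, for example on its complex orientations, which guarantees that none of its ovals dies as $s\to\infty$?
\end{question}

An answer could extend Corollary~\ref{Dividing} to curves with ovals, and turn restrictions on patchworks into restrictions on those curves.

\subsection{Convexity}

For Vinnikov curves the union in Theorem~\ref{Boundary} has only one term, so it is convex.

\begin{question}
Label the boundary roots and fix their arguments, as in the definition of $\U$. Do the logarithms of their absolute values, taken over a connected component of $\V$, form a set with convex closure? If so, are its facets given by a recursion like Horn's?
\end{question}

\end{document}
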